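\documentclass{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{q}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\E{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\rk{\mathrm{rank}_+}

\title{Subcube Decompositions of Rectangles and Lifting with Gadgets of Constant Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give each subcube of the discrete cube a non-negative weight, and record at each point the total weight of the subcubes containing it. If only subcubes of codimension at most $d$ are used, the resulting function is called a conical $d$-junta. G\"o\"os, Lovett, Meka, Watson and Zuckerman showed that when each of $n$ bits is shared between two players by means of a suitable gadget, every combinatorial rectangle behaves approximately like a conical junta. Their gadget has $\Theta(\log n)$ bits, and they left open whether a gadget of constant size would do.

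We show that it will. For a fixed gadget with 25 bits per player, every rectangle is described exactly by a weighted family of subcubes in which the members of codimension at least $d$ have total weight at most $2^{-d}$. The proof removes one coordinate at a time, separating a spread case from a concentrated case. It gives lifting theorems with a constant-size gadget for nondeterministic communication, for the corruption and smooth rectangle bounds, and for non-negative rank.

The size of the gadget matters in the theory of linear programming. We deduce that a linear programming relaxation which beats the ratio $7/8$ for MAX-3SAT, or $1/2$ for MAX-3XOR, by a constant on $N$ variables needs $2^{\Omega(N)}$ inequalities. Kothari, Meka and Raghavendra had proved $2^{N^{c}}$ for a small $c>0$. We also give explicit $N$-vertex graphs of bounded degree whose independent set polytopes have extension complexity $2^{\Omega(N)}$, improving the bound $2^{\Omega(N/\log N)}$ of G\"o\"os, Jain and Watson. These graphs are complements of subcube intersection graphs. Both bounds are optimal apart from the constant in the exponent.

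The lifting problems for deterministic and bounded-error decision trees are not settled here, and we end with some questions about them.
\end{abstract}

\section{Introduction}

Let $A$ and $B$ be finite sets. A \emph{gadget} is a function $g:A\times B\to\{-1,1\}$. If one player holds $x\in A^n$ and another holds $y\in B^n$, then between them they determine the point
\[
g^n(x,y)=(g(x_1,y_1),\dots,g(x_n,y_n))
\]
of the cube $Q_n=\{-1,1\}^n$. In this way a function $F$ on the cube gives rise to a matrix $F\circ g^n$. A lifting theorem says that this matrix is as complicated as $F$ is, for some pair of complexity measures. On the side of the cube such measures are built from subcubes. On the side of the matrix they are built from \emph{rectangles}, that is sets $X\times Y$ with $X\subseteq A^n$ and $Y\subseteq B^n$, and these are much harder to understand.

Raz and McKenzie \cite{RM} proved a lifting theorem for deterministic communication. G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ} proved a structure theorem for a single rectangle, their Junta Theorem, and deduced lifting for nondeterministic communication and several related models. Randomised communication was treated by G\"o\"os, Pitassi and Watson \cite{GPW}. In these results, and in later refinements such as \cite{CFKMP,LMMPZ}, the gadget has to grow. Beame and Koroth \cite{BK} found obstacles to running the usual arguments with small index and inner product gadgets. Gadgets of constant size are known to work for measures related to polynomial degree, as in Sherstov's pattern matrix method \cite{Sh}. There are also results for total functions which lose a polynomial factor (see \cite{KLMY,BBCDL} and the references there).

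One reason for wanting a small gadget comes from linear programming. Chan, Lee, Raghavendra and Steurer \cite{CLRS} showed that linear programs for constraint satisfaction problems can be compared with the Sherali--Adams hierarchy. Kothari, Meka and Raghavendra \cite{KMR} made the comparison much sharper by strengthening the Junta Theorem. Their reduction replaces each variable by a block of variables whose number is governed by $|A|$. Since $|A|$ is a power of $n$, the lower bound obtained for $N$ variables has the form $2^{N^c}$ with $c$ small. A gadget of constant size removes this loss.

Our approach has a loose parallel in the work of Johnson and Markstr\"om \cite{JM} on subcube intersection graphs. Their upper bound for a Ramsey problem is an induction on dimension with two cases. If the subcubes in a family are all large then averaging over the points of the cube is effective. If one of them is small then they project onto it, and the drop in dimension pays for the step. Our proof also has two cases, in each coordinate. When the functions describing a rectangle are spread out in that coordinate we average. When one of them is concentrated, projecting the coordinate away lowers its norm, and the drop pays for fixing a coordinate of a subcube. The Helly property of subcubes, on which much of \cite{JM} rests, appears in our construction of polytopes.

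We now fix some notation. As in \cite{JM}, a subcube of $Q_n$ is written as a vector $u\in\{-1,1,*\}^n$, with $*$ marking the free coordinates. We write $|u|$ for its codimension and $1_u$ for its indicator function. A \emph{weighted family} of subcubes is a function $w:\{-1,1,*\}^n\to[0,\infty)$, and its \emph{sum} is the function $\sum_u w(u)1_u$ on $Q_n$. A \emph{conical $d$-junta} is the sum of a weighted family supported on subcubes of codimension at most $d$. Any non-negative function of at most $d$ coordinates is an example. For $S\subseteq[n]$ let $\chi_S(z)=\prod_{i\in S}z_i$. Unless we say otherwise, expectations are taken with respect to the uniform distribution, and $\|f\|=(\E f^2)^{1/2}$. We write $[\,\cdot\,]$ for the indicator of a statement and $t_+$ for $\max(t,0)$. Logarithms have base 2.

A gadget is \emph{balanced} if each of its rows and columns sums to zero. Let $\gamma(g)$ be the least number such that
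\[
|\E_{a,b}\, f(a)g(a,b)h(b)|\leq\gamma(g)\|f\|\|h\|
\]
for all real functions $f$ on $A$ and $h$ on $B$. This is the spectral norm of $g$ divided by $\sqrt{|A||B|}$. For $\lambda\geq2$ we call $g$ \emph{$\lambda$-good} if it is balanced and $\gamma(g)\leq 1/(800\lambda^2)$. The definition does not involve $n$. In the appendix we check that balanced versions of the inner product and index gadgets, of fixed size, are 2-good.

We consider three kinds of problem. The first is to describe a single rectangle by subcubes; this is done in Section 2, and everything else follows from it. The second is to bound the number of rectangles needed to cover a matrix. The third is to bound the size of linear programs. The last section lists some problems which our method does not reach.

\section{Junta problems}

Let $g$ be a balanced gadget. Given $f:A^n\to[0,\infty)$ and $h:B^n\to[0,\infty)$, define their \emph{profile} to be the function
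\[
K_{f,h}(z)=\E\left(f(x)h(y)\mid g^n(x,y)=z\right)
\]
on $Q_n$. When $f$ and $h$ are the indicators of the two sides of a rectangle $R$ we write $K_R$. Thus $K_R(z)$ is the probability that a random encoding of $z$ lies in $R$.

The Junta Theorem of \cite{GLMWZ} concerns the inner product gadget on $b$ bits, where $b$ is at least a large multiple of $\log n$. It says that $K_R$ agrees with a conical $O(d)$-junta up to a factor $1\pm2^{-\Omega(b)}$ and an additive error $2^{-\Omega(db)}$. The following was left open there.

\begin{q}\label{junta:q}
Is there a gadget, independent of $n$, for which the profile of every rectangle is approximated in this way by conical juntas?
\end{q}

The answer is yes, and it is convenient to prove an exact statement.

\begin{theorem}\label{main:thm}
Let $g$ be $\lambda$-good. For every $n\geq0$ and all $f:A^n\to[0,\infty)$ and $h:B^n\to[0,\infty)$ there is a weighted family $w$ of subcubes of $Q_n$ such that
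\[
K_{f,h}=\sum_u w(u)1_u\qquad\text{and}\qquad\sum_u w(u)\lambda^{|u|}\leq\|f\|\|h\|.
\]
\end{theorem}

For a rectangle we have $\|f\|\|h\|\leq1$. Discarding the subcubes of codimension more than $d$ therefore answers Question \ref{junta:q}, with no multiplicative error.

\begin{cor}\label{junta:cor}
Let $g$ be $\lambda$-good. For every rectangle $R\subseteq A^n\times B^n$ and every integer $d\geq0$ there is a conical $d$-junta $p$ with
\[
0\leq K_R(z)-p(z)\leq\lambda^{-d-1}\quad\text{for all }z\in Q_n.
\]
\end{cor}

For the balanced inner product gadget on $b\geq25$ bits we may take $\lambda=2^{\Omega(b)}$, so the error is $2^{-\Omega(db)}$ whatever the relation between $b$ and $n$. This order of $\log\lambda$ is best possible in Theorem \ref{main:thm}: taking $n=1$ and a rectangle with one element shows that $\lambda\leq\sqrt{|A||B|}/2$.

The work lies in the case of one coordinate. It is easy to write a non-negative function on $Q_1$ as a sum of subcubes. For the induction we need the weights to be sums of products, with one factor depending only on $f$ and the other only on $h$.

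\begin{lemma}\label{one:lem}
Let $g$ be $\lambda$-good, and let $\cF$ and $\cH$ be finite sets of non-negative functions on $A$ and $B$ respectively. There are disjoint finite sets $J_*,J_1,J_{-1}$, and maps $\phi_j:\cF\to[0,\infty)$ and $\psi_j:\cH\to[0,\infty)$ for $j$ in their union, such that for all $f\in\cF$, $h\in\cH$ and $z\in\{-1,1\}$,
\begin{equation}\label{split:eq}
K_{f,h}(z)=\sum_{j\in J_*\cup J_z}\phi_j(f)\psi_j(h).
\end{equation}
Moreover, putting $\lambda_j=1$ for $j\in J_*$ and $\lambda_j=\lambda$ for $j\in J_1\cup J_{-1}$, we have
\begin{equation}\label{norm:eq}
\sum_j\lambda_j\phi_j(f)^2\leq\|f\|^2\qquad\text{and}\qquad\sum_j\lambda_j\psi_j(h)^2\leq\|h\|^2.
\end{equation}
\end{lemma}

It is essential that no constant factor appears in (\ref{norm:eq}), since the lemma will be applied $n$ times.

The spread case uses Grothendieck's inequality, a tool applied to communication problems by Linial and Shraibman \cite{LS}. By Krivine's bound \cite{Kr} the real Grothendieck constant is less than 2. We need the inequality in its dual form, which follows from the usual one by separating a point from the convex hull of the sign matrices of rank one.

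\begin{theorem}[Grothendieck]\label{groth:thm}
Let $(p_i)$ and $(q_j)$ be finite families of vectors of norm at most $1$ in a real Hilbert space. There are random signs $\sigma_i,\tau_j\in\{-1,1\}$, defined on a common finite probability space, such that $\langle p_i,q_j\rangle=2\,\E\,\sigma_i\tau_j$ for all $i,j$.
\end{theorem}

We also use the elementary identity (\ref{nand:eq}) below. It can be read as choosing a player at random to certify that a rare event has not happened on both sides. This idea is familiar from the disjointness protocol of H\aa stad and Wigderson \cite{HW}, and from the protocol for AND of Braverman, Garg, Pankratov and Weinstein \cite{BGPW}.

\begin{proof}[Proof of Lemma \ref{one:lem}]
We let all the maps vanish at the zero function. Any other $f$ can be divided by its mean, and $\phi_j$ multiplied by that mean afterwards, and similarly for $h$. So we may assume that every function in $\cF$ and $\cH$ has mean 1. Put
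\[
M=20\lambda,\qquad s=\|f-1\|,\qquad t=\|h-1\|,\qquad \Delta=\E_{a,b}\,f(a)g(a,b)h(b).
\]
Then $\gamma(g)\leq1/(2M^2)$, $\|f\|^2=1+s^2$ and $\|h\|^2=1+t^2$. As $g$ is balanced, the uniform distribution on $g^{-1}(z)$ has density $1+zg$ on $A\times B$, and so
\[
K_{f,h}(z)=1+z\Delta.
\]
Balance also shows that $\Delta$ is unchanged if a constant is subtracted from $f$ or from $h$.

Let $\tilde h$ be $h$ minus a median of $h$. A median minimises $\E|h-c|$ over all constants $c$. Comparing with $c=0$ and $c=1$ gives the first of the inequalities
\begin{equation}\label{median:eq}
\E|\tilde h|\leq\min(1,t),\qquad \|\tilde h\|^2=t^2+(\E\tilde h)^2\leq2t^2,
\end{equation}
and the second follows from the first. Define $\tilde f$ in the same way; it satisfies (\ref{median:eq}) with $s$ in place of $t$.

Say that a function $D$ on $\cF\times\cH$ has \emph{cost} $(c(f),c'(h))$ if it can be written as a finite sum $D(f,h)=\sum_j\phi_j(f)\psi_j(h)$ with $\phi_j,\psi_j\geq0$, $\sum_j\phi_j(f)^2\leq c(f)$ and $\sum_j\psi_j(h)^2\leq c'(h)$. Costs add when functions are added, and multiply when functions are multiplied. We will find a function $\rho(f,h)$, not depending on $z$, such that
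\begin{itemize}
\item[(a)] $1-\rho$ has cost $(1+3s^2/M,\ 1+3t^2/M)$;
\item[(b)] for each $z\in\{-1,1\}$, $\rho+z\Delta$ has cost $(8s^2/M,\ 8t^2/M)$.
\end{itemize}
This is enough. Let $J_*$ index the terms in (a) and $J_z$ the terms in (b). Then (\ref{split:eq}) holds, and
\[
\sum_j\lambda_j\phi_j(f)^2\leq1+\frac{3+16\lambda}{M}s^2\leq1+s^2=\|f\|^2,
\]
with the same calculation for $h$.

Define
\begin{align*}
\alpha_1&=\frac{s}{M}[s<M], & \alpha_2&=[s\geq M], & \alpha_3&=[s<M]\,\E|\tilde f|,\\
\beta_1&=\frac{t}{M}[t<M], & \beta_2&=\E|\tilde h|, & \beta_3&=[t\geq M],
\end{align*}
and let $\rho=\alpha_1\beta_1+\alpha_2\beta_2+\alpha_3\beta_3$. All six numbers lie in $[0,1]$. The $\alpha_i$ depend only on $f$ and the $\beta_i$ only on $h$. The three conditions
\[
\text{(1) } s<M\text{ and }t<M,\qquad\text{(2) } s\geq M,\qquad\text{(3) } s<M\text{ and }t\geq M
\]
partition $\cF\times\cH$ into regions, and $\alpha_i\beta_i$ vanishes outside region $i$.

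We first prove (a). For $\alpha,\beta\in[0,1]$ and $\kappa>0$ we have
\begin{equation}\label{nand:eq}
1-\alpha\beta=\frac{1}{1+\kappa}(1+\kappa\alpha)(1-\beta)+\frac{\kappa}{1+\kappa}(1-\alpha)\left(1+\frac{\beta}{\kappa}\right),
\end{equation}
and all the factors here are non-negative. Also
\[
\frac{(1+\kappa\alpha)^2+\kappa(1-\alpha)^2}{1+\kappa}=1+\kappa\alpha^2,\qquad
\frac{(1-\beta)^2+\kappa(1+\beta/\kappa)^2}{1+\kappa}=1+\frac{\beta^2}{\kappa}.
\]
Attaching the square root of each coefficient in (\ref{nand:eq}) to each of its two factors, we see that $1-\alpha_i\beta_i$ has cost $(1+\kappa\alpha_i^2,\ 1+\beta_i^2/\kappa)$. Take $\kappa=1,M,1/M$ for $i=1,2,3$ respectively. At most one $\alpha_i\beta_i$ is non-zero, so $1-\rho=\prod_i(1-\alpha_i\beta_i)$. This has cost $(c,c')$, where
\begin{align*}
c&=(1+\alpha_1^2)(1+M\alpha_2^2)(1+\alpha_3^2/M),\\
c'&=(1+\beta_1^2)(1+\beta_2^2/M)(1+M\beta_3^2).
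\end{align*}
If $s<M$ then (\ref{median:eq}) gives
\[
c\leq\left(1+\frac{s^2}{M^2}\right)\left(1+\frac{\min(1,s^2)}{M}\right)\leq1+\frac{3s^2}{M},
\]
and in the same way $c'\leq1+3t^2/M$ if $t<M$. If $s\geq M$ then $c=1+M\leq1+s^2/M$. If $t\geq M$ then $c'\leq(1+1/M)(1+M)\leq1+3M\leq1+3t^2/M$. This proves (a).

For (b), fix $z$ and let $D_i$ be equal to $\rho+z\Delta$ in region $i$ and to zero elsewhere. We bound the cost of each $D_i$.

Region 1 is the spread case. Define functions $p_f$ and $q_h$ on $A$ by
\[
p_f(a)=\frac{f(a)-1}{s},\qquad q_h(a)=\frac{2M^2}{t}\,\E_b\,g(a,b)(h(b)-1),
\]
taking $p_f=0$ if $s=0$ and $q_h=0$ if $t=0$. Both have norm at most 1, the second because $\gamma(g)\leq1/(2M^2)$. Theorem \ref{groth:thm} gives random signs $\sigma_f,\tau_h$ on a finite probability space $(\Omega,\pi)$ with
\[
\Delta=\frac{st}{2M^2}\,\E_a\,p_f(a)q_h(a)=\frac{st}{M^2}\sum_{\omega\in\Omega}\pi(\omega)\sigma_f(\omega)\tau_h(\omega).
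\]
It follows that
\begin{align*}
D_1&=\alpha_1\beta_1\sum_\omega\pi(\omega)\left(1+z\sigma_f(\omega)\tau_h(\omega)\right)\\
&=\sum_\omega\sum_{\epsilon=\pm1}\left(\sqrt{2\pi(\omega)}\,\alpha_1[\sigma_f(\omega)=\epsilon]\right)\left(\sqrt{2\pi(\omega)}\,\beta_1[\tau_h(\omega)=z\epsilon]\right).
\end{align*}
So $D_1$ has cost $(2\alpha_1^2,2\beta_1^2)$, and hence cost $(2s^2/M,\ 2t^2/M)$.

In region 2 the function $f$ is concentrated. Let $v_f(b)=\E_a\,f(a)g(a,b)$. This lies in $[-1,1]$ because $f$ is non-negative with mean 1. We have $\Delta=\E_b\,v_f(b)\tilde h(b)$, and so
\begin{align*}
D_2&=\alpha_2\,\E_b\left(|\tilde h(b)|+zv_f(b)\tilde h(b)\right)\\
&=\sum_{b\in B}\sum_{\epsilon=\pm1}\left(\sqrt{\frac{M}{|B|}}\,\alpha_2\,(1+\epsilon zv_f(b))\right)\left(\frac{(\epsilon\tilde h(b))_+}{\sqrt{M|B|}}\right).
\end{align*}
All the factors are non-negative. The squares of the first factors sum to
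\[
M\alpha_2\,\E_b\left(2+2v_f(b)^2\right)\leq4M[s\geq M]\leq4s^2/M.
\]
The squares of the second factors sum to $\|\tilde h\|^2/M\leq2t^2/M$. So $D_2$ has cost $(4s^2/M,\ 2t^2/M)$.

For $D_3$, exchange the roles of $f$ and $h$ in the last paragraph, and then multiply each factor depending on $f$ by $[s<M]$. This shows that $D_3$ has cost $(2s^2/M,\ 4t^2/M)$. Adding the three costs gives (b).
\end{proof}

We now pass to $n$ coordinates by projection, much as a hypercontractive inequality is deduced from its one-dimensional case.

\begin{proof}[Proof of Theorem \ref{main:thm}]
We use induction on $n$. If $n=0$ then $f$ and $h$ are numbers, and we give the unique subcube weight $fh$.

For $n\geq1$ write $x=(x',x_n)$, $y=(y',y_n)$ and $z=(z',z_n)$. Apply Lemma \ref{one:lem} to
\[
\cF=\{f(x',\cdot):x'\in A^{n-1}\},\qquad\cH=\{h(y',\cdot):y'\in B^{n-1}\},
\]
and define non-negative functions on $A^{n-1}$ and $B^{n-1}$ by
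\[
f_j(x')=\phi_j(f(x',\cdot)),\qquad h_j(y')=\psi_j(h(y',\cdot)).
\]
Conditional on $g^n(x,y)=z$ the pairs $(x_i,y_i)$ are independent, with $(x_i,y_i)$ uniform on $g^{-1}(z_i)$. Averaging first over the last pair and using (\ref{split:eq}), we get
\[
K_{f,h}(z)=\sum_{j\in J_*\cup J_{z_n}}K_{f_j,h_j}(z').
\]
Let $w_j$ be the weighted family in $Q_{n-1}$ which the induction hypothesis gives for $f_j$ and $h_j$. For a subcube $u'$ of $Q_{n-1}$ and $\epsilon\in\{-1,1,*\}$ put $w(u',\epsilon)=\sum_{j\in J_\epsilon}w_j(u')$. Then $w$ has sum $K_{f,h}$. By the Cauchy--Schwarz inequality,
\[
\sum_uw(u)\lambda^{|u|}\leq\sum_j\lambda_j\|f_j\|\|h_j\|\leq\Big(\sum_j\lambda_j\|f_j\|^2\Big)^{1/2}\Big(\sum_j\lambda_j\|h_j\|^2\Big)^{1/2}.
\]
Averaging (\ref{norm:eq}) over $x'$ and over $y'$ shows that the right-hand side is at most $\|f\|\|h\|$.
\end{proof}

\section{Covering problems}

A covering problem asks how many simple pieces are needed to make up a given set. Let $F$ be a $\{0,1\}$-valued function defined on some subset of $Q_n$, taking the value 1 at least once. Let $C(F)$ be the least $d$ such that every point with value 1 lies in a subcube of codimension at most $d$ containing no point with value 0. This is the nondeterministic query complexity of $F$.

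Similarly, let $\mathrm{cov}(F\circ g^n)$ be the least number of rectangles which between them contain every pair with value 1 and no pair with value 0. Its logarithm is the nondeterministic communication complexity. When $F$ is defined everywhere, $\mathrm{cov}(F\circ g^n)$ is the biclique cover number of a bipartite graph. Equivalently, as noted in \cite{JM}, it is the least dimension in which the complement of that graph is a subcube intersection graph.

\begin{theorem}\label{cover:thm}
If $g$ is $\lambda$-good then
\[
\lambda^{C(F)}\leq\mathrm{cov}(F\circ g^n)\leq(2n|A|+1)^{C(F)}.
\]
\end{theorem}

For gadgets with $\Omega(\log n)$ bits a lower bound of this kind was proved in \cite{GLMWZ}. The lower bound passes to any gadget which has $g$ as a submatrix. In particular it holds with $\lambda=2$ for the ordinary inner product on 26 bits.

\begin{proof}
The preimage under $g^n$ of a subcube $u$ is a disjoint union of $|A|^{|u|}$ rectangles, one for each choice of $x$ on the fixed coordinates. Using all subcubes of codimension at most $d=C(F)$ which contain no point with value 0, we get a cover by at most $\sum_{i\leq d}\binom ni(2|A|)^i\leq(2n|A|+1)^d$ rectangles.

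Conversely, suppose that $R_1,\dots,R_r$ is a cover. The function $\sum_iK_{R_i}$ is at least 1 where $F=1$ and is zero where $F=0$. By Theorem \ref{main:thm} it is the sum of a weighted family $w$ with $\sum_uw(u)\lambda^{|u|}\leq r$. No subcube of positive weight contains a point with value 0. Hence there is a point $z$ with $F(z)=1$ such that every subcube of positive weight containing $z$ has codimension at least $C(F)$. These subcubes have total weight at least 1, and so $r\geq\lambda^{C(F)}$.
\end{proof}

The factor $n$ in the upper bound comes only from counting subcubes. It disappears if we allow weights and keep track of the total weight on both sides. Let $0\leq\theta<1\leq\Theta\leq\infty$. Say that a weighted family of subcubes, or of rectangles, \emph{$(\theta,\Theta)$-represents} a function if its sum lies in $[0,\theta]$ where the function is 0 and in $[1,\Theta]$ where the function is 1. For rectangles, the least total weight in the case $(0,\infty)$ is the fractional cover number. The case $(1/2,\infty)$ corresponds to the corruption bound and the class SBP, and finite $\Theta$ corresponds to the smooth rectangle bound and the class WAPP (see \cite{GLMWZ}).

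\begin{theorem}\label{frac:thm}
Let $g$ be $\lambda$-good and let $0<\delta<1-\theta$. If $F\circ g^n$ is $(\theta,\Theta)$-represented by rectangles of total weight $W$, then $F$ is $(\frac{\theta}{1-\delta},\frac{\Theta}{1-\delta})$-represented by subcubes of codimension at most $\log(W/\delta)/\log\lambda$ and total weight at most $W/(1-\delta)$.

Conversely, if $F$ is $(\theta,\Theta)$-represented by subcubes of codimension at most $d$ and total weight $W$, then $F\circ g^n$ is $(\theta,\Theta)$-represented by rectangles of total weight at most $|A|^dW$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main:thm} to each rectangle and combine the results using the given weights. Averaging over the encodings of a point preserves upper and lower bounds, so the resulting family $w$ $(\theta,\Theta)$-represents $F$. It satisfies $\sum_uw(u)\lambda^{|u|}\leq W$. The subcubes with $\lambda^{|u|}>W/\delta$ therefore have total weight at most $\delta$. Discard them and divide the other weights by $1-\delta$.

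For the converse, split the preimage of each subcube into rectangles as in the previous proof.
\end{proof}

The same truncation applies to randomised protocols. The acceptance probability of a protocol using $c$ bits is the sum of a family of rectangles of total weight at most $2^c$. Its average over the encodings of $z$ is therefore within $\delta$ of a conical $d$-junta with $d\leq(c+\log(1/\delta))/\log\lambda$.

\section{Linear programming problems}

The \emph{non-negative rank} $\rk$ of a matrix is the least number of non-negative matrices of rank one which sum to it. Yannakakis \cite{Y} showed that it controls the size of linear programs. We use only the following consequence of Farkas' lemma. Suppose that a non-empty polyhedron is defined by $r$ inequalities and any number of equations. An affine function which is non-negative on it agrees there with a non-negative combination of the $r$ slacks and the constant 1. So a matrix obtained by evaluating such functions at points of the polyhedron has non-negative rank at most $r+1$.

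Kothari, Meka and Raghavendra \cite{KMR} bounded the non-negative rank of $P\circ g^n$ in terms of conical juntas when $g$ has $\Omega(\log n)$ bits. Theorem \ref{main:thm} gives such a bound for every good gadget.

\begin{theorem}\label{rank:thm}
Let $g$ be $\lambda$-good, let $P:Q_n\to[0,1]$ be a polynomial of degree at most $d$, and let $\epsilon>0$. If $P+\epsilon$ is not a conical $d$-junta then
\[
\rk(P\circ g^n)>\epsilon^2\lambda^{2d+2}.
\]
\end{theorem}

\begin{proof}
Suppose that $P(g^n(x,y))=\sum_{i=1}^rf_i(x)h_i(y)$ with $f_i,h_i\geq0$ and $r\leq\epsilon^2\lambda^{2d+2}$. Then $P=\sum_iK_{f_i,h_i}$. The terms $f_i(x)h_i(y)$ are non-negative with sum at most 1, so
\[
\sum_i\|f_i\|^2\|h_i\|^2=\E_{x,y}\sum_i(f_i(x)h_i(y))^2\leq1.
\]
By Theorem \ref{main:thm}, $P$ is the sum of a weighted family $w$ with
\[
\sum_uw(u)\lambda^{|u|}\leq\sum_i\|f_i\|\|h_i\|\leq\sqrt r\leq\epsilon\lambda^{d+1}.
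\]
Write $P=p+e$, where $p$ is the contribution of the subcubes of codimension at most $d$. The subcubes contributing to $e$ have total weight at most $\epsilon$.

Expand $e=\sum_S\hat e(S)\chi_S$. The coefficients in the corresponding expansion of any $1_u$ have absolute values summing to 1, and so $\sum_S|\hat e(S)|\leq\epsilon$. Since $P$ and $p$ have degree at most $d$, we have $\hat e(S)=0$ when $|S|>d$. Hence
\[
P+\epsilon=p+\Big(\epsilon-\sum_S|\hat e(S)|\Big)+\sum_{|S|\leq d}\left(|\hat e(S)|+\hat e(S)\chi_S\right).
\]
Each term after $p$ is a non-negative function of at most $d$ coordinates. So $P+\epsilon$ is a conical $d$-junta, which is a contradiction.
\end{proof}

For the rest of this section $k=2^{24}$, and $g$ is the index gadget $g(a,b)=b_a$, where $A=[k]$ and $B$ is the set of vectors in $\{-1,1\}^k$ with sum zero. It is 2-good (see the appendix).

We follow \cite{CLRS,KMR} in the definition of a relaxation and in the reduction below. Fix a constraint satisfaction problem with Boolean variables. For an instance $I$ and an assignment $y$, let $I(y)$ be the fraction of constraints satisfied. A \emph{linear relaxation of size $r$} on $N$ variables consists of a polyhedron defined by $r$ inequalities, a point of it for each $y\in Q_N$, and for each instance $I$ an affine function whose value at the point for $y$ is $I(y)$. The polyhedron may have any dimension, but it does not depend on $I$. The value which the relaxation gives to $I$ is the supremum of this affine function over the polyhedron.

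The value given to $I$ by the \emph{Sherali--Adams relaxation of degree $d$} is, by duality, the least $c$ such that $c-I$ is a conical $d$-junta. For $0\leq s\leq c\leq1$, a relaxation is a \emph{$(c,s)$-approximation} if it gives value at most $c$ to every instance with $\max_yI(y)\leq s$.

\begin{theorem}\label{SA:thm}
Suppose that a linear relaxation of size $r$ is a $(c,s)$-approximation on $N\geq kn$ variables. Let $\epsilon>0$, and let $d$ be at least the arity of the constraints and satisfy $r+1\leq\epsilon^24^{d+1}$. Then the Sherali--Adams relaxation of degree $d$ gives value at most $c+\epsilon$ to every instance on $n$ variables with optimum at most $s$.
\end{theorem}

In \cite{KMR} the number $N$ is a power of $n$. Here it is linear in $n$.

\begin{proof}
Let $I$ be such an instance, with variables $z_1,\dots,z_n$. Label $kn$ of the $N$ variables as $y_{i,a}$, with $i\in[n]$ and $a\in[k]$. For $x\in A^n$ let $I_x$ be the instance obtained from $I$ by replacing each $z_i$ with $y_{i,x_i}$. Its optimum is at most $s$, so $c$ minus its affine function is non-negative on the polyhedron.

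Regard each $y\in B^n$ as an assignment, setting any unlabelled variables to 1. Then $c-I_x(y)=(c-I)(g^n(x,y))$, and so $\rk((c-I)\circ g^n)\leq r+1$. The function $c-I$ takes values in $[0,1]$ and has degree at most $d$. By Theorem \ref{rank:thm}, $c+\epsilon-I$ is a conical $d$-junta.
\end{proof}

To apply this we need a result of Grigoriev \cite{Gr} and Schoenebeck \cite{Sc}. They proved it for the sum of squares hierarchy, which is stronger than Sherali--Adams.

\begin{theorem}[Grigoriev, Schoenebeck]\label{GS:thm}
For every $\epsilon>0$ there is $\delta>0$ such that for all large $n$ there are instances of MAX-3XOR and MAX-3SAT on $n$ variables, with optimum at most $\frac12+\epsilon$ and $\frac78+\epsilon$ respectively, to which the Sherali--Adams relaxation of degree $\lfloor\delta n\rfloor$ gives value $1$.
\end{theorem}

\begin{theorem}\label{csp:thm}
Fix $0<\epsilon<1/16$. A linear relaxation on $N$ variables which is a $(1-\epsilon,\frac12+\epsilon)$-approximation for MAX-3XOR, or a $(1-\epsilon,\frac78+\epsilon)$-approximation for MAX-3SAT, has size $2^{\Omega(N)}$.
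\end{theorem}

The simplex of all probability distributions on $Q_N$ is an exact relaxation of size $2^N$, so only the constant in the exponent can be improved.

\begin{proof}
Put $n=\lfloor N/k\rfloor$ and $d=\lfloor\delta n\rfloor$, with $\delta$ from Theorem \ref{GS:thm} and $N$ large. If the size $r$ satisfied $r+1\leq\epsilon^24^d$, then Theorem \ref{SA:thm}, applied with $\epsilon/2$, would show that the instance in Theorem \ref{GS:thm} has Sherali--Adams value at most $1-\epsilon/2$. Hence $r+1>\epsilon^24^d$.
\end{proof}

We turn to exact descriptions. The \emph{extension complexity} of a polytope is the least number of inequalities defining a polyhedron which projects onto it. Rothvo{\ss} \cite{Ro} showed by counting that some polytopes with vertices in $\{0,1\}^N$ have extension complexity $2^{\Omega(N)}$, which leaves the problem of finding one. A natural candidate is the independent set polytope of an $N$-vertex graph, the convex hull of the indicator vectors of its independent sets. Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{FMPTW} obtained the lower bound $2^{\Omega(\sqrt N)}$ for explicit graphs. The best earlier bound we know of is $2^{\Omega(N/\log N)}$, due to G\"o\"os, Jain and Watson \cite{GJW}.

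\begin{theorem}\label{stab:thm}
There is an explicit infinite family of graphs $G$ of bounded degree whose independent set polytopes have extension complexity $2^{\Omega(|V(G)|)}$. Each $G$ is the complement of the intersection graph of a family of subcubes of codimension $3$.
\end{theorem}

As in \cite{GJW}, the graphs record the conflicts in a system of parity constraints on an expander. The linear functional in the proof is the standard one for such systems, from \cite{Gr}.

\begin{proof}
For a set $U$ of vertices of a graph, let $\partial U$ be the set of edges with exactly one end in $U$. There is a constant $\eta>0$ and an explicit infinite family of cubic graphs $H$ such that $|\partial U|\geq\eta|U|$ whenever $U$ contains at most half of the vertices (see \cite{HLW}). Take such an $H$ with $m$ vertices, where $m$ is large, and identify its edge set with $[n]$, where $n=3m/2$.

Choose signs $c_v$ for $v\in V(H)$ with product $-1$. Say that $z\in Q_n$ \emph{satisfies} $v$ if $\chi_{\partial\{v\}}(z)=c_v$. The product of all the $\chi_{\partial\{v\}}$ is 1, so no $z$ satisfies every vertex. Hence
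\[
P(z)=m-1-\sum_v\frac{1+c_v\chi_{\partial\{v\}}(z)}{2}
\]
takes values in $[0,m]$.

We define a family of subcubes of $\{-1,1\}^{[n]\times[k]}$. For each vertex $v$, with edges $e_1,e_2,e_3$, each $(a_1,a_2,a_3)\in[k]^3$, and each triple of signs $\epsilon_1,\epsilon_2,\epsilon_3$ with product $c_v$, take the subcube
\[
\{y:y_{e_i,a_i}=\epsilon_i\text{ for }i=1,2,3\}.
\]
Let $G$ have these $4k^3m$ subcubes as its vertices, two being adjacent if they are disjoint. Disjoint subcubes come from equal or adjacent vertices of $H$, so every degree in $G$ is at most $16k^3$.

For $x\in A^n$ let $V_x$ be the set of those subcubes for which $a_i=x_{e_i}$ for $i=1,2,3$. For a point $y$ let $T_y$ be the set of subcubes containing $y$, which is independent in $G$. Then $|V_x\cap T_y|$ is the number of vertices of $H$ satisfied by $(y_{e,x_e})_{e\in[n]}$, and so is at most $m-1$. By the Helly property, pairwise intersecting subcubes have a common point, so every independent set of $G$ is contained in some $T_y$. Thus the inequality $\sum_{u\in V_x}\xi_u\leq m-1$ holds for every point $\xi$ of the independent set polytope. For $y\in B^n$ its slack at $T_y$ is $P(g^n(x,y))$. If the extension complexity is $r$, it follows that
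\[
\rk(P\circ g^n)\leq r+1.
\]

Let $d=\lfloor\eta m/5\rfloor$, which is at least 3. We claim that $P+\frac12$ is not a conical $d$-junta. Call $U\subseteq V(H)$ \emph{small} if $|U|<m/4$, and write $c(U)=\prod_{v\in U}c_v$. The map $\partial$ preserves symmetric differences, so by expansion distinct small sets have distinct boundaries. We may therefore define a linear functional $L$ on the real functions on $Q_n$ by setting $L(\chi_{\partial U})=c(U)$ for small $U$, and $L(\chi_S)=0$ for all other $S$. Then $L(1)=1$ and $L(P)=-1$.

Let $u$ be a subcube of $Q_n$ whose set $J$ of fixed coordinates has size at most $d$. Let $\mathcal U$ be the family of small sets $U$ with $\partial U\subseteq J$. The symmetric difference of two members of $\mathcal U$ has fewer than $m/2$ vertices and has boundary inside $J$, so it has at most $d/\eta<m/4$ vertices. Thus $\mathcal U$ is a group under symmetric difference. Since $1_u=2^{-|J|}\sum_{S\subseteq J}\chi_S(u)\chi_S$, we have
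\[
L(1_u)=2^{-|J|}\sum_{U\in\mathcal U}\chi_{\partial U}(u)c(U).
\]
The summand is a character of $\mathcal U$, so the sum is either $0$ or $|\mathcal U|$. Hence $L$ is non-negative on conical $d$-juntas. As $L(P+\frac12)<0$, the claim follows.

Applying Theorem \ref{rank:thm} to $P/m$ with $\epsilon=1/(2m)$ gives $r+1>4^d/m^2$. This is $2^{\Omega(|V(G)|)}$ because $k$ and $\eta$ are constants.
\end{proof}

\section{Further Questions}

Theorem \ref{main:thm} treats one rectangle at a time. If a rectangle is cut in two, the families we construct for the halves need not refine the family for the whole. For this reason we do not obtain a decision tree from a protocol, and the following well-known problem is not answered by our results.

\begin{q}
Is there a fixed gadget $g$ such that, for every partial function $F$, the deterministic communication complexity of $F\circ g^n$ is at least a constant multiple of the decision tree depth of $F$? Is the same true for bounded-error randomised complexity?
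\end{q}

We have made no attempt to optimise constants, and those hidden in Theorems \ref{csp:thm} and \ref{stab:thm} are tiny. Some condition on the gadget is needed. For $g(a,b)=ab$ on $\{-1,1\}^2$, which has $\gamma(g)=1$, there is a rectangle with profile $(1+\chi_{[n]})/4$, and this is far from every conical $(n-1)$-junta.

\begin{q}
Let $g$ be balanced with $\gamma(g)<1$. Is the profile of every rectangle within $O(\lambda^{-d})$ of a conical $d$-junta, for some $\lambda>1$ depending only on $g$?
\end{q}

Finally, Lee, Raghavendra and Steurer \cite{LRS} related positive semidefinite rank to sums of squares using a gadget which grows with $n$. An analogue of Lemma \ref{one:lem} for functions whose values are positive semidefinite matrices might allow a fixed gadget there too. Our proof uses medians and positive parts, and we do not know what should replace them.

\section*{Appendix: Two good gadgets}

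Here we verify that the two gadgets used above are good.

\begin{lemma}
(i) Let $A=B=\{0,1\}^l\times\{0,1\}$ and
\[
g((a,a_0),(b,b_0))=(-1)^{a\cdot b+a_0+b_0}.
\]
Then $g$ is balanced and $\gamma(g)=2^{-l/2}$.

(ii) Let $k$ be even, let $A=[k]$, let $B$ be the set of vectors in $\{-1,1\}^k$ with sum zero, and let $g(a,b)=b_a$. Then $g$ is balanced and $\gamma(g)=(k-1)^{-1/2}$.
\end{lemma}

\begin{proof}
In (i), changing $a_0$ or $b_0$ changes the sign of $g$, so $g$ is balanced. Its matrix is the tensor product of a Hadamard matrix of order $2^l$ with a $2\times2$ sign matrix of rank one. Its spectral norm is therefore $2^{l/2+1}$, and dividing by $2^{l+1}$ gives $\gamma(g)$.

In (ii), balance follows from the definition of $B$ and the symmetry $b\mapsto-b$. Since the coordinates of $b$ sum to zero, $\E\,b_ab_{a'}=-1/(k-1)$ for $a\neq a'$. By balance it is enough to consider $f$ with mean zero, and for such $f$
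\[
\E_b\left(\E_af(a)b_a\right)^2=\frac{1}{k^2}\left(1+\frac{1}{k-1}\right)\sum_af(a)^2=\frac{\|f\|^2}{k-1}.\qedhere
\]
\end{proof}

For $l\geq24$ the first gadget is $\lambda$-good with $\lambda=2^{l/4}/29>2$. It has $l+1$ bits per player. It is a submatrix of the ordinary inner product on $l+2$ bits, as we see by using the vectors $(a,a_0,1)$ and $(b,1,b_0)$. The second gadget is 2-good when $k=2^{24}$, since then $\gamma(g)<1/3200$.

\end{document}
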